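\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[british]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem*{rem*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sq}{\subseteq}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The uniform power alternative in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

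\begin{document}
\maketitle

\begin{abstract}
We show that, for every surface of finite type, there is an integer $N$ such that the $N$--th powers of any two mapping classes either commute or generate a free group of rank two. The free group is undistorted, and we determine which of its elements are pseudo-Anosov when it is irreducible. As applications, we find pseudo-Anosovs among uniformly short positive words, and we prove the product set growth dichotomy for arbitrary finite subsets of mapping class groups.
\end{abstract}

\section{Introduction}

A group $G$ satisfies the \emph{power alternative} if any two elements $f,g\in G$ have powers $f^n,g^n$, with $n\geq 1$, that either commute or generate a free group of rank two. This is a sharp two-generator form of the Tits alternative. Wise asked whether it holds in all CAT(0) groups \cite{Bes}; it does in right-angled Artin groups \cite{Bau}, but not in general \cite{LM}. Ping-pong normally produces an exponent that depends on $f$ and $g$. Following Hagen, Martin and Sartori \cite{HMS}, one says that the power alternative is \emph{uniform} if one exponent works for all pairs. Negative curvature alone does not yield statements of this kind: uniformly short free subgroups can fail to exist for non-elementary actions on trees \cite{BF}, and in acylindrically hyperbolic groups \cite{SS}.

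For the mapping class group $\Mod(\Sigma)$ of a surface, freeness of large powers goes back to McCarthy \cite{McC} and Ivanov \cite{Iva}, and it is subsumed by Koberda's construction of right-angled Artin subgroups \cite{Kob}. The exponents in the latter, and in its geometric and effective versions \cite{CLM,Run}, depend on the mapping classes involved. Uniform exponents are known for particular kinds of pairs: Hamidi-Tehrani treated positive multitwists \cite{HT}, Fujiwara treated two pseudo-Anosovs \cite{Fuj}, and Mangahas treated reducible classes with overlapping supports \cite{Man10,Man13}. In pure braid groups no powers are needed at all \cite{LeM}. To the best of our knowledge, the uniform power alternative for $\Mod(\Sigma)$ itself has remained open.

The following is our main result.

\begin{thmintro}\label{A}
Let $\Sigma$ be a connected orientable surface of finite type. There exists an integer $N=N(\Sigma)\geq 1$ such that, for all $f,g\in\Mod(\Sigma)$, the subgroup $\langle f^N,g^N\rangle$ is either abelian or free of rank two.
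\end{thmintro}

Theorem~\ref{A} passes to subgroups and to finite-index overgroups. Thus it also applies, for instance, to handlebody groups and to automorphism groups of closed orientable surface groups.

We deduce it from a more precise statement. From now on, $\Sigma$ has genus $\gamma$, has $p$ punctures and no boundary, and satisfies $\xi(\Sigma):=3\gamma-3+p\geq 1$. Nothing is lost by this, as the mapping class group of any other surface as in Theorem~\ref{A} embeds in that of such a surface. Let $\Mod(\Sigma)[3]$ be the finite-index subgroup acting trivially on $H_1(\Sigma;\Z/3\Z)$.

\begin{thmintro}\label{B}
There exists $N=N(\Sigma)$ such that the following hold for all non-commuting $f,g\in\Mod(\Sigma)[3]$ and all integers $m,n$ with $|m|,|n|\geq N$.
\begin{enumerate}
\item The elements $f^m,g^n$ freely generate an undistorted free subgroup of $\Mod(\Sigma)$.
\item If no curve is fixed by both $f$ and $g$, then every element of $\langle f^m,g^n\rangle$ that is not conjugate to a power of $f^m$ or $g^n$ is pseudo-Anosov.
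\end{enumerate}
\end{thmintro}

\begin{rem*}
Part~(2) was known when $f,g$ are both pseudo-Anosov \cite{Fuj}, and when both are reducible and have canonical reduction systems that together fill $\Sigma$ \cite{Man13}. Its hypothesis here is the weakest possible. Theorem~\ref{A} has no analogue for three elements, and $N$ must depend on $\Sigma$ (see Section~\ref{sec:sharp}).
\end{rem*}

Our strategy comes from the work of Fioravanti and Kerr on graph products \cite{FK}. They make a word $f^mg^n$ loxodromic on several trees at once, with uniformly bounded exponents. The obstruction is that one element can fold, or ``crease'', a long stretch of the axis of the other. They bound this in terms of translation lengths \cite[Proposition~3.5]{FK}, and they dispose of the remaining cancellations by avoiding boundedly many ratios $m/n$ \cite[Lemma~3.7]{FK}. We carry out this plan with the curve graphs of subsurfaces in place of trees.

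In our setting, bounded creasing is a familiar consequence of acylindricity (compare \cite{Fuj}). Two further observations make it sufficient. First, when $f$ is pseudo-Anosov, the creases caused by \emph{all} powers of $g$ occur in a single window of the axis of $f$, of uniformly many periods (Lemma~\ref{lem:window}). Second, when $f,g$ are reducible with no common fixed curve, every curve meets a pair of overlapping supports. Mangahas's ping-pong on such a pair \cite{Man10} can then be pushed to show that the curve is moved (Proposition~\ref{prop:reducible}).

\subsection{Applications to growth}

Mangahas showed that a subgroup containing a pseudo-Anosov contains one of uniformly bounded length in any \emph{symmetric} generating set \cite{Man13}. Her words involve conjugates, and hence inverses. Theorem~\ref{B} allows us to use positive words only.

\begin{thmintro}\label{C}
There exists $N=N(\Sigma)$ with the following property. For every nonempty subset $U\sq\Mod(\Sigma)$, there are $1\leq n\leq N$ and $w\in U^n\cap\Mod(\Sigma)[3]$ such that the curves fixed by $w$ are exactly those with finite $\langle U\rangle$--orbit. In particular, if $\langle U\rangle$ contains a pseudo-Anosov, then so does $U^n$.
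\end{thmintro}

Product set growth was established for free groups by Safin \cite{Saf} and for hyperbolic groups by Delzant and Steenbock \cite{DS}. Kerr proved the following dichotomy for symmetric subsets of mapping class groups \cite{Ker}, and the restriction to symmetric subsets persists in \cite{FK}. We remove it.

\begin{thmintro}\label{D}
There exist $\alpha,\beta>0$, depending only on $\Sigma$, such that every nonempty finite subset $U\sq\Mod(\Sigma)$ satisfies at least one of the following:
\begin{itemize}
\item $\langle U\rangle$ has a finite-index subgroup with infinite centre;
\item $|U^n|\geq(\alpha|U|)^{\beta n}$ for every $n\geq 1$.
\end{itemize}
\end{thmintro}

\textbf{Plan of the paper:} Section~\ref{sec:prelim} recalls what we need about pure mapping classes and curve graphs. Theorems~\ref{A}, \ref{B} and~\ref{C} are proved in Section~\ref{sec:main}. Section~\ref{sec:sharp} contains examples delimiting these results, and Section~\ref{sec:growth} proves Theorem~\ref{D}.

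\section{Preliminaries}\label{sec:prelim}

This section collects known results in the form in which we will use them.

\subsection{Pure mapping classes}

A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves, and a \emph{multicurve} is a set of pairwise disjoint curves. We regard the components of the complement of a multicurve as punctured surfaces. For $U\sq\Mod(\Sigma)$, we write $\Fix(U)$ for the set of curves fixed by all elements of $U$.

A mapping class is \emph{pure} if it has a representative that fixes a (possibly empty) multicurve pointwise, preserves each complementary component, and induces on each of them either a pseudo-Anosov or the trivial mapping class. A subgroup is \emph{pure} if all its elements are. Pure subgroups are torsion-free, and a pure element that fixes no curve is pseudo-Anosov. For pure $f$, the \emph{canonical reduction system} $\partial f$ consists of the curves in $\Fix(f)$ that cross no curve in $\Fix(f)$.

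\begin{lem}[\cite{BLM,Iva}]\label{lem:pure}
The following hold.
\begin{enumerate}
\item The subgroup $\Mod(\Sigma)[3]$ is pure.
\item A pure element $f$ is pseudo-Anosov or trivial on each component of $\Sigma\setminus\partial f$. The set $\Fix(f)$ consists of $\partial f$ and the curves in the components of the second kind. All other curves have infinite $\langle f\rangle$--orbit.
\item If a pure subgroup $H$ preserves a multicurve $\sigma$, then it preserves each curve of $\sigma$, each of its sides, and each component $Y$ of $\Sigma\setminus\sigma$. The image $H_Y$ of $H$ in $\Mod(Y)$ is pure. The kernel of $H\to\prod_YH_Y$ consists of multitwists along $\sigma$, and it is central in $H$.
\item Solvable subgroups of $\Mod(\Sigma)$ are virtually abelian.
\end{enumerate}
\end{lem}

\subsection{Actions on curve graphs}

Let $\C(\Sigma)$ be the curve graph, which is the Farey graph if $\xi(\Sigma)=1$. We write $\tau(f)$ for the stable translation length of $f$ on $\C(\Sigma)$. An \emph{axis} of a loxodromic element is any geodesic line from its repelling to its attracting fixed point; it need not be invariant. The following is classical for the Farey graph.

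\begin{thm}[\cite{MM1,Bow}]\label{thm:curve}
The graph $\C(\Sigma)$ is hyperbolic. Every pseudo-Anosov $f$ is loxodromic, has an axis, and satisfies $\tau(f)\geq c$ for a constant $c=c(\Sigma)>0$. The action of $\Mod(\Sigma)$ is acylindrical: for every $r$ there are $L,R$ such that, given two points at distance $\geq L$, at most $R$ elements move both by $\leq r$.
\end{thm}

If $f$ is a pseudo-Anosov in a pure group $G$, let $E(f)\leq G$ be the stabiliser of its pair of fixed points. This is virtually cyclic by acylindricity, and so it is infinite cyclic. If $h\in G$ conjugates a non-trivial element of $E(f)$ into $E(f)$, then $h$ preserves this pair of points and lies in $E(f)$. In particular, $E(f)$ is the centraliser of $f$ in $G$, and an element outside $E(f)$ has no non-zero power in $E(f)$.

We identify a geodesic line $A$ with $\R$, and write $\pi_A\colon\C(\Sigma)\to\R$ for a nearest-point projection.

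\begin{lem}\label{lem:hyp}
There is $\kappa=\kappa(\Sigma)\geq 2$ such that the following hold for all geodesic lines $A,A'$ and all points $x,y$.
\begin{enumerate}
\item If $|\pi_Ax-\pi_Ay|>\kappa$, then $d(x,y)\geq d(x,A)+|\pi_Ax-\pi_Ay|+d(y,A)-\kappa$. In particular, we always have $|\pi_Ax-\pi_Ay|\leq d(x,y)+\kappa$.
\item If $A$ is an axis of $f$, then for all $m\in\Z$ we have
\[ |\pi_A(f^mx)-\pi_Ax-m\tau(f)|\leq\kappa \qquad\text{and}\qquad |d(f^mx,A)-d(x,A)|\leq\kappa. \]
\item If $\diam\pi_A(A')>D>2\kappa$, then $A'$ can be parametrised so that $d(A(t),A'(t))\leq\kappa$ for all $t$ in an interval of length $D-2\kappa$.
\end{enumerate}
\end{lem}

These are standard facts about hyperbolic spaces. For part~(2), note that $f^mA$ is uniformly close to $A$. Hence the function $x\mapsto\pi_A(f^mx)-\pi_Ax$ has uniformly bounded oscillation, and its average along an orbit of $f^m$ is $m\tau(f)$.

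Given a pure subgroup $H$, choose a maximal multicurve $\sigma\sq\Fix(H)$. We call the components $Y$ of $\Sigma\setminus\sigma$ with $\xi(Y)\geq 1$ the \emph{pieces} of $H$. There are at most $\xi(\Sigma)$ of them. The other components are pairs of pants, on which $H$ acts trivially.

\begin{lem}\label{lem:pieces}
For each piece $Y$, the group $H_Y$ fixes no curve of $Y$. If it is abelian, then it is generated by a pseudo-Anosov. If all the groups $H_Y$ are abelian, then so is $H$.
\end{lem}
\begin{proof}
The first claim is the maximality of $\sigma$. If $H_Y$ is abelian, it preserves $\partial h$ for each $h\in H_Y$. So its non-trivial elements are pseudo-Anosov, and $H_Y=E(h)$ for any one of them. Finally, if all $H_Y$ are abelian, then $H$ is nilpotent by Lemma~\ref{lem:pure}(3), hence virtually abelian. Roots are unique in torsion-free nilpotent groups, so $H$ is abelian.
\end{proof}

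\subsection{Subsurface projections}

A \emph{domain} is a connected essential subsurface other than a pair of pants. Annuli are allowed, and for an annulus $Y$ we take $\partial Y$ to be its core. A multicurve \emph{cuts} $Y$ if it has nonempty projection to the curve graph $\C(Y)$. We write $d_Y(\alpha,\beta)$ for the diameter of the union of the projections of two multicurves cutting $Y$. Domains $Y,Z$ \emph{overlap} if $\partial Y$ cuts $Z$ and $\partial Z$ cuts $Y$. If $\partial Y$ cuts $Z$ but the two do not overlap, then $Y$ is properly nested in $Z$, and every curve cutting $Y$ also cuts $Z$.

\begin{thm}[\cite{MM2,Beh}, see also \cite{Man10}]\label{thm:proj}
There is $B=B(\Sigma)$ such that the projection of any multicurve to any domain has diameter $<B$, and such that the following hold.
\begin{enumerate}
\item If $Y,Z$ overlap and $d_Z(\alpha,\partial Y)\geq B$, then $\alpha$ cuts $Y$ and $d_Y(\alpha,\partial Z)<B$.
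\item If all vertices of a geodesic of $\C(\Sigma)$ cut a proper domain $Y$, then their projections to $\C(Y)$ form a set of diameter $\leq B$.
\item Given multicurves $\alpha,\beta$, only finitely many domains $Y$ satisfy $d_Y(\alpha,\beta)\geq B$. Moreover, fixing a word norm $|\cdot|$ on $\Mod(\Sigma)$, there is $C$ such that all $w\in\Mod(\Sigma)$ satisfy
\[ \sum_{Y\,:\,d_Y(\alpha,w\beta)\geq B}d_Y(\alpha,w\beta)\ \leq\ C|w|+C. \]
\end{enumerate}
\end{thm}

The last inequality is half of the Masur--Minsky distance formula, applied to markings extending $\alpha$ and $\beta$. We will also use that stabilisers of multicurves are undistorted \cite{MM2}.

For a pure element $f$, let $\A(f)$ be the set of its \emph{active} domains. These are the components of $\Sigma\setminus\partial f$ on which $f$ is pseudo-Anosov, together with the annuli around the curves of $\partial f$ that are adjacent to no such component. Near a curve of the latter kind, $f$ is a non-zero power of the Dehn twist. By Lemma~\ref{lem:pure}(2), a curve is fixed by $f$ exactly when it cuts no domain in $\A(f)$. Decreasing $c$ so that $c\leq 1$ and so that Theorem~\ref{thm:curve} holds for all subsurfaces, we have
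\begin{equation}\label{eq:transl}
d_Y(\alpha,f^m\alpha)\geq c|m| \qquad\text{whenever $Y\in\A(f)$ and $\alpha$ cuts $Y$.}
\end{equation}

\section{Finding free subgroups and short pseudo-Anosovs}\label{sec:main}

This section proves Theorems~\ref{A}, \ref{B} and~\ref{C}. Everything rests on the following result, which we will later apply to the pieces of a general pair. Call a word \emph{$N$--large} in $f,g$ if it has the form
\begin{equation}\label{eq:word}
w=f^{m_1}g^{n_1}\cdots f^{m_k}g^{n_k}, \qquad k\geq 1,\quad |m_i|,|n_i|\geq N.
\end{equation}

\begin{thm}\label{thm:core}
There exists $N=N(\Sigma)$ with the following property. Let $f,g$ be non-commuting elements of a pure subgroup $G\leq\Mod(\Sigma)$, with $\Fix(f)\cap\Fix(g)=\emptyset$. Then every $N$--large word $w$ in $f,g$ is pseudo-Anosov. Moreover, there is $C=C(f,g)$ such that $\sum_i(|m_i|+|n_i|)\leq C|w|+C$.
\end{thm}

The statement is symmetric in $f$ and $g$, as one sees by inverting $w$. Subsection~\ref{sub:pA} proves it when one of the two elements is pseudo-Anosov, and Subsection~\ref{sub:red} when neither is.

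\subsection{The bounded creasing property}\label{sub:crease}

We begin with the analogue of \cite[Proposition~3.5]{FK}. We include the usual commutator argument, as it is essential that the bound is a uniform number of periods.

\begin{prop}[Bounded creasing]\label{prop:crease}
There is an integer $M=M(\Sigma)\geq 1$ with $Mc\geq\kappa$ and the following property. Let $G$ be pure, let $f\in G$ be a pseudo-Anosov with axis $A$, and consider $h\in G\setminus E(f)$.
\begin{enumerate}
\item If $h$ is pseudo-Anosov with axis $A'$ and $\tau(h)\leq\tau(f)$, then $\diam\pi_A(A')\leq M\tau(f)$.
\item In any case, $\diam\pi_A(hA)\leq M\tau(f)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part~(2) is part~(1) applied to $hfh^{-1}\notin E(f)$. For part~(1), take $L,R$ from Theorem~\ref{thm:curve} for $r=12\kappa$, and choose $M\geq(L+2\kappa)/c+2R+2$. Suppose that $\diam\pi_A(A')>M\tau(f)$. By Lemma~\ref{lem:hyp}(3), the two axes are $\kappa$--close along an interval $I$ of length at least $L+2(R+1)\tau(f)$.

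By Lemma~\ref{lem:hyp}(2), the element $f^i$ sends $A(t)$ within $2\kappa$ of $A(t+i\tau(f))$. Similarly, for a suitable sign $\epsilon$, the element $h^{\pm1}$ sends $A(t)$ within $4\kappa$ of $A(t\pm\epsilon\tau(h))$, provided that both parameters lie in $I$. Therefore, if $t\in I$ is at least $(R+1)\tau(f)$ away from the ends of $I$, each of the commutators
\[ f^ihf^{-i}h^{-1},\qquad 0\leq i\leq R, \]
moves $A(t)$ by at most $12\kappa$. There are two such points $A(t)$ at distance $L$, so two of these $R+1$ commutators coincide. Thus $h$ commutes with a non-zero power of $f$, contradicting $h\notin E(f)$.
\end{proof}

In the situation of the proposition, we abbreviate
\[ \pi:=\pi_A,\qquad \tau:=\tau(f),\qquad \theta:=M\tau\geq\kappa. \]
The next lemma describes how $h$ acts away from the part of $A$ that it can crease.

\begin{lem}\label{lem:away}
Consider $h\in G\setminus E(f)$ and a point $x$ with $t:=\dist(\pi x,\pi(h^{-1}A))>\kappa$. Then
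\[ d(hx,A)\geq d(x,A)+t+d(A,hA)-\kappa \qquad\text{and}\qquad \dist(\pi(hx),\pi(hA))\leq\kappa. \]
\end{lem}
\begin{proof}
We have $d(hx,A)=d(x,h^{-1}A)$, so the first inequality follows from Lemma~\ref{lem:hyp}(1) by letting $y$ range over $h^{-1}A$. In particular, $d(hx,A)>d(x,A)$. If the second inequality failed, we could apply this to $h^{-1}$ and $hx$, and we would get $d(x,A)>d(hx,A)$.
\end{proof}

\subsection{Pairs containing a pseudo-Anosov}\label{sub:pA}

In this subsection $f$ is pseudo-Anosov, and $g\in G\setminus E(f)$ is either reducible or pseudo-Anosov with $\tau(g)\leq\tau(f)$. Up to swapping the two elements, this covers all pairs in Theorem~\ref{thm:core} that include a pseudo-Anosov.

Each set $\pi(g^lA)$ with $l\neq0$ has diameter $\leq\theta$. In principle, these sets could be scattered along $A$, in which case a power of $f$ could carry one to another. This does not happen.

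\begin{lem}\label{lem:window}
There is an interval $J\sq\R$ of length $\leq 9\theta$ containing $\pi(g^lA)$ for all $l\neq0$. If $g$ is reducible, we can also require $J$ to contain $\pi(q)$, for any given $q\in\Fix(g)$.
\end{lem}
\begin{proof}
We first define a $g$--invariant subgraph $Q$ with $\diam\pi(Q)\leq5\theta$. If $g$ is reducible, take $Q=\{q\}$. Otherwise, let $Q$ be the union of the $\langle g\rangle$--translates of an axis $A'$ of $g$. This lies within $\kappa$ of $A'$, so Lemma~\ref{lem:hyp}(1) and Proposition~\ref{prop:crease}(1) give $\diam\pi(Q)\leq\theta+4\kappa\leq5\theta$.

Choose $a\in A$ and $z\in Q$ with $d(a,z)=d(A,Q)$, and consider $l\neq 0$. As $g^lz\in Q$, we have
\[ d(g^la,g^lz)=d(A,Q)\leq d(g^lz,A). \]
By Lemma~\ref{lem:hyp}(1), this forces $|\pi(g^la)-\pi(g^lz)|\leq\kappa$. Since $g^l\notin E(f)$, the set $\pi(g^lA)$ has diameter $\leq\theta$, so it lies within $2\theta$ of $\pi(Q)$. Let $J$ be the closed $2\theta$--neighbourhood of the convex hull of $\pi(Q)$.
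\end{proof}

\begin{prop}\label{prop:pA}
For these pairs, the conclusion of Theorem~\ref{thm:core} holds with any $N\geq17M$.
\end{prop}
\begin{proof}
Call a vertex $x$ \emph{near} if $\dist(\pi x,J)\leq3\kappa$, and \emph{far} otherwise. If $x$ is near and $|m|\geq17M$, Lemma~\ref{lem:hyp}(2) gives
\[ \dist(\pi(f^mx),J)\geq|m|\tau-13\theta>3\kappa \qquad\text{and}\qquad d(f^mx,A)\geq d(x,A)-\kappa. \]
So $f^m$ takes near vertices to far vertices. By Lemmas~\ref{lem:away} and~\ref{lem:window}, every $g^n$ with $n\neq0$ takes far vertices to near vertices. Combining the estimates, and using $|m|\tau-15\theta\geq|m|\tau/9$, we see that every near vertex $x$ satisfies
\[ d(g^nf^mx,A)\geq d(x,A)+|m|\tau/9+d(A,g^nA). \]
Now let $w$ be as in \eqref{eq:word}. Iterating, we obtain for every near vertex $x$ that
\begin{equation}\label{eq:gain}
d(w^{-1}x,A)\geq d(x,A)+\sum_{i=1}^k\Big(|m_i|\tau/9+d(A,g^{n_i}A)\Big).
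\end{equation}
In particular, $w$ fixes no near vertex. If $w$ fixed a far vertex $x$, then $g^{n_k}x$ would be a near vertex fixed by $g^{n_k}f^{m_1}g^{n_1}\cdots f^{m_k}$. The inverse of this element is $N$--large, so this is impossible too. Hence $w$ fixes no curve, and it is pseudo-Anosov.

It remains to bound the exponents. Below, $C$ denotes constants that depend on $f,g$ but not on $w$. By \eqref{eq:gain}, we have $k\leq\sum|m_i|\leq C|w|+C$.

Suppose that $g$ is pseudo-Anosov, with axis $A'$. The set $\pi_{A'}(A)$ is bounded, as otherwise $\pi_A(A')$ would be unbounded by Lemma~\ref{lem:hyp}(3). Parts (1) and (2) of the same lemma then give $d(A,g^nA)\geq|n|\tau(g)-C$. So \eqref{eq:gain} also bounds $\sum|n_i|$.

Suppose instead that $g$ is reducible. Pick $Y\in\A(g)$ and a curve $q$ of $\partial Y$, and arrange that $\pi(q)\in J$. Fix far vertices $a_-,a_+\in A$ on the two sides of $J$. Let $x$ be far, with $\pi x$ on the side of $a_+$, say. Suppose that a geodesic $[x,a_+]$ contains a vertex $y$ with $d(y,q)\leq1$. Then $\pi y$ lies within $1+\kappa$ of $J$, and Lemma~\ref{lem:hyp}(1) yields
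\[ d(x,y)+d(y,a_+)> d(x,A)+|\pi x-\pi a_+|+2(2\kappa-1)-2\kappa\geq d(x,a_+), \]
which is absurd. So all vertices of $[x,a_+]$ cut $Y$. By Theorem~\ref{thm:proj}(2), the far vertices project to a bounded subset of $\C(Y)$.

Fix a near vertex $x_1$ and a far vertex $x_2$. Write $w=u_ig^{n_i}v_i$, isolating the $i$--th power of $g$. Both $u_i^{-1}x_1$ and $v_ix_2$ are far, so \eqref{eq:transl} gives
\[ d_{u_iY}(x_1,wx_2)=d_Y(u_i^{-1}x_1,g^{n_i}v_ix_2)\geq c|n_i|-C. \]
The domains $u_iY$ are distinct, because $u_j^{-1}u_i$ is $N$--large for $i<j$, hence pseudo-Anosov. Theorem~\ref{thm:proj}(3) now gives $\sum|n_i|\leq C|w|+Ck+C$, which concludes the proof.
\end{proof}

\subsection{Pairs of reducible elements}\label{sub:red}

We now assume that $f$ and $g$ are both reducible, with no common fixed curve. Here the curve graph of $\Sigma$ is of no help, since the fixed curves of $f$ and $g$ can be adjacent in it. Instead, we let each curve select the domains in which it is seen to move.

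\begin{lem}\label{lem:overlap}
For every curve $\alpha$, there are overlapping domains $Y\in\A(f)$ and $Z\in\A(g)$ such that $\alpha$ cuts at least one of them.
\end{lem}
\begin{proof}
As $\alpha$ is not fixed by both elements, it cuts a domain in $\A(f)\cup\A(g)$. Choose such a domain $Y$ that is maximal under nesting; by symmetry, say that $Y\in\A(f)$. Since $f$ is reducible, $\partial Y$ contains a curve. This is fixed by $f$, hence not by $g$, so it cuts some $Z\in\A(g)$. If $Y$ and $Z$ did not overlap, then $Y$ would be properly nested in $Z$ and $\alpha$ would cut $Z$, against maximality.
\end{proof}

\begin{prop}\label{prop:reducible}
For these pairs, the conclusion of Theorem~\ref{thm:core} holds with any $N\geq4B/c$.
\end{prop}
\begin{proof}
Let $Y\in\A(f)$ and $Z\in\A(g)$ be any overlapping domains. Partition the multicurves $\alpha$ that cut $Y$ into
\[ \mathcal N_Y:=\{\alpha\mid d_Y(\alpha,\partial Z)<B\} \qquad\text{and}\qquad \mathcal F_Y:=\{\alpha\mid d_Y(\alpha,\partial Z)\geq B\}. \]
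Define $\mathcal N_Z$ and $\mathcal F_Z$ symmetrically. Note that $\partial Z\in\mathcal N_Y$ and $\partial Y\in\mathcal N_Z$. By Theorem~\ref{thm:proj}(1), we have $\mathcal F_Y\sq\mathcal N_Z$ and $\mathcal F_Z\sq\mathcal N_Y$. By \eqref{eq:transl}, for $\alpha\in\mathcal N_Y$ and $|m|\geq N$, we have
\begin{equation}\label{eq:push}
d_Y(f^m\alpha,\partial Z)>c|m|-B\geq3B.
\end{equation}
Thus $f^m\mathcal N_Y\sq\mathcal F_Y$, and likewise $g^n\mathcal N_Z\sq\mathcal F_Z$ for $|n|\geq N$. It follows that every word $w$ as in \eqref{eq:word} satisfies
\[ w\,\mathcal N_Z\sq f^{m_1}\mathcal N_Y\sq\mathcal F_Y \qquad\text{and}\qquad w^{-1}\mathcal N_Y\sq\mathcal F_Z\sq\mathcal N_Y. \]
In particular, $w\,\partial Y$ cuts $Y$, so $wY\neq Y$.

Suppose for a contradiction that $w$ fixes a curve $\alpha$, and choose $Y,Z$ as in Lemma~\ref{lem:overlap}. Then $\alpha\in\mathcal N_Y\cup\mathcal N_Z$. Up to exchanging $(f,Y,w)$ with $(g,Z,w^{-1})$, we can assume that $\alpha\in\mathcal N_Z$. Then $\alpha=w\alpha$ lies in $f^{m_1}\mathcal N_Y$, and \eqref{eq:push} gives $d_Y(\alpha,\partial Z)>3B$. On the other hand, $w^{-j}\partial Z\in\mathcal N_Y$ for all $j\geq0$. Hence
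\[ d_{w^jY}(\alpha,\partial Z)=d_Y(\alpha,w^{-j}\partial Z)>2B \qquad\text{for all $j\geq 0$}. \]
The domains $w^jY$ are distinct, since positive powers of $w$ are $N$--large. This contradicts Theorem~\ref{thm:proj}(3). So $w$ is pseudo-Anosov.

To bound the exponents, fix one overlapping pair $Y,Z$. Writing $w=uf^{m_i}v$, the multicurves $u^{-1}\partial Z$ and $v\,\partial Y$ lie in $\mathcal N_Y$. Therefore
\[ d_{uY}(\partial Z,w\,\partial Y)\geq c|m_i|-2B\geq c|m_i|/2\geq B. \]
Writing $w=ug^{n_i}v$, the multicurves $u^{-1}\partial Z$ and $v\,\partial Y$ lie in $\mathcal N_Z$, and we get $d_{uZ}(\partial Z,w\,\partial Y)\geq c|n_i|/2\geq B$. As in Proposition~\ref{prop:pA}, the $k$ translates of $Y$ that appear here are distinct, and so are the $k$ translates of $Z$. We conclude by Theorem~\ref{thm:proj}(3).
\end{proof}

This completes the proof of Theorem~\ref{thm:core}. There are only finitely many types of surface $Y$ with $1\leq\xi(Y)\leq\xi(\Sigma)$. From now on, $N$ is a constant for which Theorem~\ref{thm:core} holds on all of them.

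\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Let $f,g\in\Mod(\Sigma)[3]$ be non-commuting, and let $|m|,|n|\geq N$. A reduced word in $f^m,g^n$ is conjugate either to a power of a generator or to an $N$--large word. So part~(2) of Theorem~\ref{B} is immediate from Theorem~\ref{thm:core}.

In general, Lemma~\ref{lem:pieces} provides a piece $Y$ of $\langle f,g\rangle$ on which the restrictions $f_Y,g_Y$ do not commute and have no common fixed curve. By Theorem~\ref{thm:core}, the elements $f_Y^m,g_Y^n$ freely generate a free group, and hence so do $f^m,g^n$. Every reduced word in these generators becomes $N$--large after multiplying it by at most one letter on each side. Thus $\langle f_Y^m,g_Y^n\rangle$ is undistorted in $\Mod(Y)$, again by Theorem~\ref{thm:core}. Restriction to $Y$ is a homomorphism defined on a finite-index subgroup of a multicurve stabiliser, and the latter is undistorted in $\Mod(\Sigma)$. So $\langle f^m,g^n\rangle$ is undistorted in $\Mod(\Sigma)$, proving part~(1).

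Theorem~\ref{A} follows with exponent $Nd$, where $d$ is the index of $\Mod(\Sigma)[3]$.
\end{proof}

\subsection{Combining supports}

We turn to Theorem~\ref{C}. The next lemma plays the role of \cite[Lemma~3.7]{FK}. Set $\xi:=\xi(\Sigma)$.

\begin{lem}\label{lem:combine}
Let $f,g$ lie in a pure subgroup. There is a set $\Psi\sq\Q$ with $|\Psi|\leq\xi$ such that
\[ \Fix(f^mg^n)=\Fix(f)\cap\Fix(g) \]
for all $m,n\geq N$ with $m/n\notin\Psi$.
\end{lem}
\begin{proof}
Set $H:=\langle f,g\rangle$, and let $\sigma$ be the multicurve defining its pieces. Let $\sigma_0\sq\sigma$ consist of the curves adjacent to a piece. Each component $P$ of $\Sigma\setminus\sigma_0$ is either a piece or a union of pairs of pants. In the second case, $H_P$ consists of multitwists along $\sigma\cap P$, by Lemma~\ref{lem:pure}(3). Recording exponents, we obtain a homomorphism $t_e\colon H\to\Z$ for each curve $e\in\sigma\setminus\sigma_0$. Each piece $Y$ with $H_Y$ abelian also gives a homomorphism $H\to H_Y\cong\Z$.

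There are at most $\xi$ homomorphisms in this list, since $\sigma\setminus\sigma_0$ and one curve from each piece form a multicurve. Each non-zero one vanishes on $f^mg^n$ for at most one ratio $m/n$. Let $\Psi$ be the set of these ratios, and take $w=f^mg^n$ as in the statement.

The element $w$ is pseudo-Anosov on every piece $Y$. This follows from Theorem~\ref{thm:core} if $H_Y$ is non-abelian, and from Lemma~\ref{lem:pieces} and the choice of $\Psi$ otherwise. So a curve $\alpha\in\Fix(w)$ cuts no piece. Either $\alpha\in\sigma_0$, in which case $H$ fixes it, or $\alpha$ lies in a union of pairs of pants $P$ as above. In the latter case, $t_e(w)=0$ for all curves $e\in\sigma$ crossing $\alpha$. By the choice of $\Psi$, these homomorphisms $t_e$ vanish on $H$, so again $H$ fixes $\alpha$. The reverse inclusion is clear.
\end{proof}

\begin{prop}\label{prop:full}
Let $V$ be a nonempty subset of a pure subgroup. There is $w\in V^n$ with $\Fix(w)=\Fix(V)$ and $1\leq n\leq N_1:=(2N+\xi)^{(\xi+1)^2}$.
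\end{prop}
\begin{proof}
Pick $w_1\in V$. If $\Fix(w_i)\neq\Fix(V)$, choose $v\in V$ that moves a curve of $\Fix(w_i)$. By Lemma~\ref{lem:combine}, there is $n\in[N,N+\xi]$ such that $w_{i+1}:=w_i^Nv^n$ satisfies $\Fix(w_{i+1})\subsetneq\Fix(w_i)$. Each step multiplies the length by at most $2N+\xi$, so it suffices to show that the sequence has at most $(\xi+1)^2$ terms.

Let $\nu(w)\in[0,\xi]$ be the largest size of a multicurve in $\Fix(w)$. We claim that, if $w,w'$ are pure and $\Fix(w')\subsetneq\Fix(w)$, then either $\nu(w')<\nu(w)$, or $\nu(w')=\nu(w)$ and $|\partial w'|>|\partial w|$. This gives the required bound.

Suppose that $\nu(w')=\nu(w)$, and let $\mu\sq\Fix(w')$ be a multicurve of this size. It is maximal in $\Fix(w)$, so it contains $\partial w$, and it follows that $\partial w\sq\partial w'$. It also contains a curve from each component of $\Sigma\setminus\partial w$ on which $w$ is trivial, other than pairs of pants. If we had $\partial w=\partial w'$, then $w'$ would be trivial on all these components, and Lemma~\ref{lem:pure}(2) would give $\Fix(w)\sq\Fix(w')$. This proves the claim.
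\end{proof}

Finally, we need to pass to a pure subgroup without using inverses. Write $U^{\leq n}:=U\cup\dots\cup U^n$.

\begin{lem}\label{lem:schreier}
Let $G_0$ be a normal subgroup of index $d$ in a group, and let $U$ be a nonempty subset of that group. Then $V:=U^{\leq2d}\cap G_0$ generates $\langle U\rangle\cap G_0$, and $|V|\geq|U|/d$.
\end{lem}
\begin{proof}
Each element $a$ in the image of $\langle U\rangle$ modulo $G_0$ is represented by a positive word $r_a$ of length $<d$, where $r_1$ is empty. By Schreier's lemma, $\langle U\rangle\cap G_0$ is generated by the elements $r_aur_b^{-1}$, where $u\in U$ and $b$ is the image of $r_au$. We have
\[ r_aur_b^{-1}=(r_aur_{b^{-1}})(r_br_{b^{-1}})^{-1}, \]
and both bracketed words lie in $V\cup\{1\}$. Finally, at least $|U|/d$ elements $u\in U$ have the same image $a$, and for these $ur_{a^{-1}}\in V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
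Apply Proposition~\ref{prop:full} to the set $V$ given by Lemma~\ref{lem:schreier} for $G_0=\Mod(\Sigma)[3]$. By Lemma~\ref{lem:pure}(2), the curves in $\Fix(V)$ are exactly those with finite $\langle U\rangle$--orbit. If $\langle U\rangle$ contains a pseudo-Anosov, there are none, so the pure element $w$ is pseudo-Anosov.
\end{proof}

\section{Sharpness of the main theorems}\label{sec:sharp}

The first example shows that our constants cannot be independent of the surface.

\begin{exm}
Let $\Sigma$ be closed of prime genus $\gamma$, let $f$ be a rotation of order $\gamma$ permuting the handles cyclically, and let $g$ be the Dehn twist about a non-separating curve in one handle. Unless $\gamma$ divides $N$, the group $\langle f^N,g^N\rangle$ is non-abelian and has torsion. So the exponent in Theorem~\ref{A} is at least $\gamma$.

Next, let $U$ consist of the twists about a chain of $2\gamma$ curves. The group $\langle U\rangle$ contains pseudo-Anosovs, but no proper subset of the chain fills $\Sigma$. So the constant in Theorem~\ref{C} is at least $2\gamma$.
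\end{exm}

For three elements, no choice of exponent need produce a right-angled Artin group.

\begin{exm}
Suppose that $\Mod(\Sigma)$ contains $F_2\times F_2$, where $F_2=\langle a,b\rangle$. Take $f=(a,a)$, $g=(b,b)$ and $h=(a,1)$. For every $n\geq1$, the group $\langle f^n,g^n,h^n\rangle$ is the fibre product of two copies of $\langle a^n,b^n\rangle$ over the infinite cyclic quotient obtained by killing $a^n$. This group is not finitely presented \cite{BR}.
\end{exm}

Finally, the bound on the number of exceptional ratios in Lemma~\ref{lem:combine} is optimal; compare \cite[Example~4.2]{FK}.

\begin{exm}
Let $T_1,\dots,T_\xi$ be the cubes of the twists about the curves of a pants decomposition. Set $f=\prod_iT_i$ and $g=\prod_iT_i^{-i}$. If $m/n=i$, then $f^mg^n$ does not twist about the $i$--th curve, so it fixes a curve that $f$ moves.
\end{exm}

Our arguments rely on the fact that every non-trivial pure element is loxodromic on the curve graph of some domain. We know of no adequate replacement for this in the case of polynomially growing automorphisms of free groups.

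\begin{ques}
Does ${\rm Out}(F_n)$ satisfy the uniform power alternative?
\end{ques}

\section{Growth in mapping class groups}\label{sec:growth}

This section proves Theorem~\ref{D}. Given the short positive pseudo-Anosov of Proposition~\ref{prop:full}, one could now follow \cite{Ker}. We give instead a direct argument from bounded creasing.

\begin{prop}\label{prop:semigroup}
There is $N_2=N_2(\Sigma)$ with the following property. Let $V$ be a finite subset of a pure subgroup, such that $\langle V\rangle$ is non-abelian and fixes no curve. Then $V^{\leq N_2}$ contains at least $(|V|^{1/4}-1)/(3\cdot10^6)$ elements that freely generate a free semigroup.
\end{prop}
\begin{proof}
Let $f\in V^{\leq N_1}$ be a pseudo-Anosov. We use the notation of Subsection~\ref{sub:crease}, with $G=\langle V\rangle$ and $E=E(f)$. For each $h\in G\setminus E$, choose a point $p(h)\in\pi(hA)$. By Proposition~\ref{prop:crease}(2) and Lemma~\ref{lem:away},
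\begin{equation}\label{eq:star}
|\pi x-p(h^{-1})|>2\theta\quad\Longrightarrow\quad|\pi(hx)-p(h)|\leq2\theta.
\end{equation}
Let $u,v,z$ lie in distinct left cosets of $E$. Taking $h=v^{-1}u$ and $x\in u^{-1}zA$, we deduce that
\begin{equation}\label{eq:triple}
|p(u^{-1}z)-p(u^{-1}v)|>3\theta\quad\Longrightarrow\quad|p(v^{-1}z)-p(v^{-1}u)|\leq3\theta.
\end{equation}

\smallskip
{\bf Step~1.} \emph{There is a set $W\sq V^{\leq2}\setminus E$, with $|W|\geq|V|^{1/2}-1$, whose elements lie in distinct left cosets of $E$.}

This is clear if $V$ meets at least $|V|^{1/2}$ left cosets. Otherwise, more than $|V|^{1/2}$ elements $ue_i$ of $V$ lie in a single coset $uE$. As $G$ is non-abelian, there is $s\in V\setminus E$. The cosets $ue_isE$ are distinct, because $s$ conjugates no non-trivial element of $E$ into $E$. We discard the trivial coset if it occurs.

\smallskip
{\bf Step~2.} \emph{There are a subset $W_1\sq W$ with $|W_1|\geq|W|^{1/2}/3$ and numbers $r(u)$, for $u\in W_1$, with the following property. For distinct $u,v\in W_1$, the point $p(u^{-1}v)$ lies within $6\theta$ of $p(u^{-1})$ or of $r(u)$.}

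For distinct $u,v\in W$, draw an arrow $u\to v$ if $|p(u^{-1}v)-p(u^{-1})|>6\theta$. Suppose first that every element receives fewer than $|W|^{1/2}$ arrows. The underlying graph then has average degree $<2|W|^{1/2}$, so it has an independent set $W_1$ of the required size. We take $r(u):=p(u^{-1})$.

Otherwise, let $z$ receive at least $|W|^{1/2}$ arrows. Take $W_1:=\{u\mid u\to z\}$ and $r(u):=p(u^{-1}z)$. Suppose that the property fails for some $u,v\in W_1$. Applying \eqref{eq:triple} to the triples $(u,v,1)$ and $(u,v,z)$, we find that both $p(v^{-1})$ and $p(v^{-1}z)$ lie within $3\theta$ of $p(v^{-1}u)$. This contradicts $v\to z$.

\smallskip
{\bf Step~3.} \emph{There are a subset $W_2\sq W_1$ with $|W_2|\geq10^{-6}|W_1|$ and an integer $1\leq k\leq100M$ such that the elements $f^ku$, for $u\in W_2$, freely generate a free semigroup.}

We work in the circle $\R/100\theta\Z$, divided into $100$ arcs of length $\theta$. By pigeonholing, choose $W_2$ so that each of the three functions $p(u)$, $p(u^{-1})$, $r(u)$ takes values in a single arc on $W_2$. Pick a point $\zeta$ of the circle at distance $\geq20\theta$ from the last two of these arcs. The multiples of $\tau=\theta/M$ are $\theta$--dense in the circle. So there is $1\leq k\leq100M$ such that $p(u)+k\tau$ lies within $2\theta$ of $\zeta$ for all $u\in W_2$.

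Let $\Omega$ be the nonempty set of points $x$ such that $\pi x$ lies within $5\theta$ of $\zeta$ in the circle. For $u\in W_2$ and $x\in\Omega$, we have $|\pi(ux)-p(u)|\leq2\theta$ by \eqref{eq:star}. Lemma~\ref{lem:hyp}(2) then gives $f^ku\,\Omega\sq\Omega$.

By ping-pong, it remains to show that the sets $u\Omega$ are pairwise disjoint. Suppose that $ux=vy$ for some $x,y\in\Omega$ and distinct $u,v\in W_2$. By \eqref{eq:star} for $h=v^{-1}u$, either $p(u^{-1}v)$ lies within $2\theta$ of $\pi x$, or $p(v^{-1}u)$ lies within $2\theta$ of $\pi y$. Either way, one of these two points lies within $7\theta$ of $\zeta$. By Step~2, however, both are at distance at least $14\theta$ from $\zeta$. This contradiction completes Step~3.

\smallskip
The proposition follows with $N_2:=100MN_1+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Suppose that no finite-index subgroup of $\langle U\rangle$ has infinite centre. Let $d$ be the index of $\Mod(\Sigma)[3]$, and let $V$ be the generating set of $H:=\langle U\rangle\cap\Mod(\Sigma)[3]$ given by Lemma~\ref{lem:schreier}. As $H$ is torsion-free, its centre is trivial. The required inequality is obvious when $\alpha|U|\leq1$. So, by taking $\alpha$ small, we can assume that $|U|$ exceeds any given constant depending on $\Sigma$.

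By Lemma~\ref{lem:pure}(3), the group $H$ embeds in the product of the groups $H_Y$ over its pieces. An element that is trivial on all pieces with $H_Y$ non-abelian is therefore central, and hence trivial. So $H$ embeds in the product of at most $\xi$ non-abelian groups $H_Y$. In one of them, the image of $V$ has at least $(|U|/d)^{1/\xi}$ elements.

Apply Proposition~\ref{prop:semigroup} to this image, and lift the resulting elements. We obtain a basis of a free semigroup contained in $U^{\leq D}$, where $D$ depends only on $\Sigma$. At least a proportion $1/D$ of this basis lies in a single set $U^j$ with $j\leq D$. If $\alpha=\alpha(\Sigma)\leq1$ is small enough, this part of the basis has at least $(\alpha|U|)^{1/(4\xi)}$ elements. Since $|U^n|$ is non-decreasing in $n$, we get
\[ |U^n|\geq(\alpha|U|)^{\lfloor n/D\rfloor/(4\xi)}\geq(\alpha|U|)^{n/(8\xi D)} \qquad\text{for all $n\geq D$.} \]
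For $n<D$, the same bound follows from $|U^n|\geq|U|$. This proves the theorem with $\beta=1/(8\xi D)$.
\end{proof}

\end{document}
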